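\documentclass[10pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Completeness and constant scalar curvature]{Completeness of entire hypersurfaces of constant scalar curvature in Anti-de Sitter space}
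\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which entire spacelike hypersurfaces of constant scalar curvature less than $-n(n-1)$ in Anti-de Sitter $(n+1)$-space are complete, for every $n$ and without assuming convexity. Completeness holds exactly when a series of Wiener type, computed from the boundary at infinity, diverges at every point. Each point of convergence adds one boundary component to the metric completion. The same results hold in Minkowski space.
\end{abstract}

\maketitle

\section{Introduction}
Fix $n\geq2$. Anti-de Sitter geometry is modelled on the quadric
$$\mathbb H^{n,1}=\{X\in\R^{n+2}:\ X_1^2+\dots+X_n^2-X_{n+1}^2-X_{n+2}^2=-1\}.$$
Let $\Sp^n_+=\{y\in\Sp^n:\ y_{n+1}>0\}$, with its round metric $g_S$. The map
$$(y,t)\mapsto y_{n+1}^{-1}\,(y_1,\dots,y_n,\cos t,\sin t)$$
identifies the universal cover $\widetilde{AdS}^{n,1}$ of the quadric with $\Sp^n_+\times\R$, and the metric with $y_{n+1}^{-2}(g_S-dt^2)$. An \emph{entire} spacelike hypersurface is the graph $M$ of a smooth function $u:\Sp^n_+\to\R$ with $|\nabla^Su|<1$. Such a function has a $1$-Lipschitz \emph{boundary value} $f:\Sp^{n-1}\to\R$.

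Let $N$ be the future unit normal of $M$, $\lambda_1,\dots,\lambda_n$ the eigenvalues of $dN$, and $\sigma_k$ their elementary symmetric functions. The scalar curvature of $M$ is $-2\sigma_2-n(n-1)$. We study the equation
\begin{equation}\label{eq}
\sigma_2=c,\qquad \sigma_1>0,
\end{equation}
where $c$ is a positive constant. Since $\sigma_1^2>2\sigma_2$, the second condition only fixes the time orientation.

Bayard \cite{Bay} recently solved the Dirichlet problem for \eqref{eq} with convex data, as a step towards classifying its entire solutions. Every complete connected spacelike hypersurface is entire, because the vertical projection onto hyperbolic space does not decrease lengths. For constant mean curvature the converse is true, by theorems of Cheng and Yau \cite{CY} in Minkowski space and of Trebeschi \cite{Tre} in Anti-de Sitter space. For \eqref{eq} the converse fails. Knowing the entire solutions therefore does not tell us which of them are complete Riemannian manifolds, and this is the question we answer.

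For $\theta_0\in\Sp^{n-1}$ and $k\geq1$ let $A_k=\{\theta\in\Sp^{n-1}:\ 2^{-k-1}<|\theta-\theta_0|\leq2^{-k}\}$ and
\begin{equation}\label{def Ek}
E_k(\theta_0)=\{v\in\theta_0^\perp:\ |v|<1,\ \sin(f(\theta)-f(\theta_0))>v\cdot\theta\ \text{ for some }\theta\in A_k\}.
\end{equation}
Thus $E_k(\theta_0)$ is the set of slopes which fail to support the graph of $f$ from above at the scale $2^{-k}$. We measure slopes with
\begin{equation}\label{def nu}
d\nu=(1-|v|^2)^{\frac{\kappa-n}{2}}dv,\qquad \kappa=\frac{n-2}{2}+\sqrt{\frac{n^2}{4}+c}\ >\ n-1,
\end{equation}
and we call $\theta_0$ \emph{thin} if
\begin{equation}\label{series}
\sum_{k\geq1}\nu(E_k(\theta_0))<\infty.
\end{equation}

\begin{thm}\label{thm1}
An entire spacelike hypersurface of $\widetilde{AdS}^{n,1}$ satisfying \eqref{eq} is complete if and only if its boundary value has no thin point.
\end{thm}

When there are thin points, they describe exactly what is missing.

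\begin{thm}\label{thm2}
Let $M$ be an entire spacelike hypersurface of $\widetilde{AdS}^{n,1}$ satisfying \eqref{eq}. Its metric completion $\overline M$ is a topological manifold with boundary, with interior $M$. The components of $\partial\overline M$ correspond bijectively to the thin points, and each is the image of $\mathbb H^{n-1}$ by a $1$-Lipschitz, locally bi-Lipschitz embedding.
\end{thm}

For $n=2$, Theorem \ref{thm1} and the existence theorem of Bonsante and Seppi \cite{BoSe} classify the isometric immersions in $\widetilde{AdS}^{2,1}$ of the hyperbolic plane of curvature $K<-1$.

\begin{cor}\label{cor}
Let $K<-1$. Taking boundary values is a bijection from the complete connected spacelike surfaces of $\widetilde{AdS}^{2,1}$ with curvature $K$ and $\sigma_1>0$ onto the $1$-Lipschitz functions $f:\R/2\pi\mathbb Z\to\R$ such that
$$\int_{-1}^{1}\left(1+\frac{f(\theta_0+\theta)-f(\theta_0)}{|\theta|}\right)^{\sqrt{|K|}/2}\frac{d\theta}{|\theta|}=\infty\qquad\text{for every }\theta_0.$$
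\end{cor}

The proof also applies in Minkowski space $\R^{n,1}$. There, $M$ is the graph of $u:\R^n\to\R$ with $|Du|<1$, and its boundary value is the upper semi-continuous function
$$f(\theta)=\lim_{r\to\infty}(u(r\theta)-r)=\inf_{x\in\R^n}(u(x)-\theta\cdot x)\ \in[-\infty,\infty).$$
A point $\theta_0$ is thin if $f(\theta_0)$ is finite and \eqref{series} holds, where now
\begin{gather*}
E_k(\theta_0)=\{v\in\theta_0^\perp:\ f(\theta)-f(\theta_0)>v\cdot\theta\ \text{ for some }\theta\in A_k\},\\
d\nu=(1+|v|)^{-\frac{n-2}{2}}e^{-\sqrt c\,|v|}dv.
\end{gather*}

\begin{thm}\label{thm3}
Theorems \ref{thm1} and \ref{thm2} hold in $\R^{n,1}$, with $\R^{n-1}$ in place of $\mathbb H^{n-1}$.
\end{thm}

\begin{rem}
(1) In $\widetilde{AdS}^{n,1}$, if $\theta_0$ is thin then $(f(\theta)-f(\theta_0))/|\theta-\theta_0|\to-1$ as $\theta\to\theta_0$. So there are at most countably many thin points, and none if $f$ is differentiable or has Lipschitz constant less than $1$.
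\\(2) If $f(\theta)=-d\,(1-|\log d|^{-\beta})$ near $\theta_0$, where $d$ is the distance to $\theta_0$ and $\beta>0$, then $\theta_0$ is thin if and only if $\beta(\kappa-n+2)>2$. The criterion thus depends on $c$ and on $n$.
\\(3) A solution in $\widetilde{AdS}^{n,1}$ is determined by $f$ and $c$: apply the comparison principle \cite[Proposition 1.4]{Bay} to vertical translates on large compact sets. We do not address existence in $\widetilde{AdS}^{n,1}$ for $n\geq3$.
\\(4) In $\R^{n,1}$, every upper semi-continuous $f$ which is finite at three points at least is the boundary value of a solution of \eqref{eq}, by Bayard and Seppi \cite{BS}. Isolated points of $\{f>-\infty\}$ are thin. Hence the boundary values of complete solutions are exactly the upper semi-continuous functions $f\not\equiv-\infty$ without thin points.
\end{rem}

The closest earlier work is that of Bonsante, Seppi and Smillie on surfaces in $\R^{2,1}$. In \cite{BSS2} they describe the possible intrinsic geometries of entire surfaces of constant curvature. In \cite{BSS3} they give two sufficient conditions for completeness and two for incompleteness, and show that a divergent geodesic of finite length on a convex surface is asymptotic to a lightlike support plane. The idea of studying completeness one boundary point at a time is theirs. In $\widetilde{AdS}^{2,1}$, completeness was known when the boundary is a quasicircle \cite{BoSe,BDMS}. All these results concern convex surfaces. For $n\geq3$ the equation \eqref{eq} allows negative principal curvatures, and we replace convexity by a universal one-sided gradient estimate. Its proof uses the Lorentzian distance function as in \cite{CY}, and the device of forcing a negative principal curvature at a maximum point, as in \cite{Ko,Bay2,Bay}. Our barriers come from a partial Legendre transform, a classical tool for the Monge-Amp\`ere equation in dimension two.

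Section \ref{sec method} reduces Theorem \ref{thm1} to three propositions and contains a $C^0$ estimate. The gradient estimate is proved in Section \ref{sec C1} and applied to curves of finite length in Section \ref{sec curves}. The barriers are built in Section \ref{sec barriers}, and the completion is described in Section \ref{sec completion}. Appendix \ref{app A} contains a curvature computation, and Appendix \ref{app B} the elementary properties of the series.

\section{Method of proof and the $C^0$ estimate}\label{sec method}
\subsection{Notation}
We treat both geometries at once, so that Theorem \ref{thm3} is proved along with the other two. Equip $\R^{n+2}$ with
$$\la X,X\ra=X_1^2+\dots+X_n^2-X_{n+1}^2-\eps X_{n+2}^2,\qquad\eps\in\{0,1\}.$$
If $\eps=1$, let $\X=\mathbb H^{n,1}$ and let $\cs,\sn,\tn,\sh$ denote $\cos,\sin,\tan,\sinh$. If $\eps=0$, let $\X=\{X_{n+2}=-1\}\simeq\R^{n,1}$, $\cs=1$ and $\sn=\tn=\sh=\mathrm{id}$. From now on $M$ is an entire solution of \eqref{eq}, viewed as a closed submanifold of $\X$, with metric $g$ and second fundamental form $h$. Constants $C$ may depend on $M$. Points $\theta$ with $f(\theta)=-\infty$ are ignored.

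The functions
$$a_\theta(X)=\cs f(\theta)\,X_{n+1}+\sn f(\theta)\,X_{n+2}-\theta\cdot(X_1,\dots,X_n)$$
are positive on $M$. Two distinct points $x,y\in M$ are joined by a spacelike geodesic of $\X$, and its length $\ell(x,y)$ is a proper function of $x\in M$. For $\eps=1$ these facts follow from $|\nabla^Su|<1$ and
$$\la X,X'\ra+1=\frac{\cos d_S(y,y')-\cos(t-t')}{y_{n+1}\,y'_{n+1}}.$$
For $\eps=0$ they follow from $|Du|<1$, which for fixed $y$ gives $|u(x)-u(y)|\leq|x-y|-1/C$ when $|x-y|\geq1$. Up to positive factors, the family $(a_\theta)$ is equivariant under isometries preserving the time orientation. Indeed, for $\eps=1$ it consists of the $-\la\cdot,\xi\ra$ with $\xi$ a limit direction of $M$, and for $\eps=0$ it describes the lightlike hyperplanes supporting $M$ from below.

For $q\in\X$ consider on $M$ the functions $\rho=\frac12\la x-q,x-q\ra$ and $w=\la q-x,N\ra$. The Gauss formula gives
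\begin{equation}\label{rho}
|\nabla\rho|^2=w^2+2\rho+\eps\rho^2,\qquad\nabla^2\rho=(1+\eps\rho)g-wh,\qquad dw=-h(\nabla\rho,\cdot).
\end{equation}

\subsection{Coordinates adapted to a boundary point}
Fix $\theta_0$. After a rotation and a vertical translation, $\theta_0=e_n$ and $f(e_n)=0$. Put
$$a=X_{n+1}-X_n=a_{\theta_0},\qquad b=X_{n+1}+X_n,\qquad Z=(X_1,\dots,X_{n-1},0,0,X_{n+2}),$$
so that $\la X,X\ra=\la Z,Z\ra-ab$. For $\theta=(\theta',\theta_n)$ we have $a_\theta=\alpha a+\beta b-l_\theta$, where
$$\alpha=\frac{\cs f+\theta_n}{2},\qquad\beta=\frac{\cs f-\theta_n}{2}\geq0,\qquad l_\theta=\theta'\cdot(X_1,\dots,X_{n-1})-\sn f\,X_{n+2}$$
and $f=f(\theta)$. Note that $4\alpha\beta=|\theta'|^2-\eps\sn^2f$.

There is a point $\theta$ with $\beta>0$. For $\eps=1$ take $-e_n$, where $|f|<\pi$. For $\eps=0$ use \cite[Corollary 2.4]{BSS2}: if $\sigma_1$ is bounded below by a positive constant, then $f$ is finite at two points at least. One of the isometries
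\begin{equation}\label{null rot}
(a,Z,b)\mapsto\big(a,\ Z+az,\ b+2\la Z,z\ra+a\la z,z\ra+z_0\big)
\end{equation}
(with $z_0=0$ if $\eps=1$, and $z_{n+2}=0$ if $\eps=0$) turns the corresponding $a_\theta/\beta$ into $b$. We may thus assume that $f(\pm e_n)=0$, and we then say that $M$ is \emph{normalized at $\theta_0$}. In that case $\alpha\geq0$ for all $\theta$, and $a,b>0$ on $M$. For $\eps=1$, the words ``above'' and ``below'' then refer to the region $\{X_{n+1}>0\}=\Sp^n_+\times(-\frac\pi2,\frac\pi2)$.

The set $P=\{X\in\X:\ a=b=0,\ X_{n+2}<0\}$ is a copy of $\mathbb H^{n-1}$ or $\R^{n-1}$. Let $r$ be the distance in $P$ to $o=-e_{n+2}$. With the coordinate $v=(X_1,\dots,X_{n-1})/X_{n+2}$ we regard $\nu$ as a finite measure on $P$. For $\eps=1$ its density with respect to the hyperbolic volume is $(\cosh r)^{-\kappa}$. In both cases the logarithm of the density is Lipschitz. Moreover
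$$E_k(\theta_0)=\bigcup_{\theta\in A_k}H_\theta,\qquad H_\theta=\{p\in P:\ l_\theta(p)>0\}.$$

Let $\omega(t)=\sinh t\,e_n+\cosh t\,e_{n+1}$. For $p\in P$ and $Y=\tn\tau\,\omega(s)$, with $\tau>0$ and $\eps\tau<\frac\pi2$, we write
$$[p,Y]=\frac{p+Y}{\sqrt{1-\eps\la Y,Y\ra}}=\cs\tau\,p+\sn\tau\,\omega(s).$$
In these coordinates the metric of $\X$ is
\begin{equation}\label{metric}
-d\tau^2+\cs^2\tau\,g_P+\sn^2\tau\,ds^2.
\end{equation}
If $\alpha\beta>0$, then $H_\theta$ is a half-space and $l_\theta=2\sqrt{\alpha\beta}\,\sh d_\theta$ on $P$, where $d_\theta$ is the signed distance to $\partial H_\theta$. With $t_\theta=\frac12\log(\alpha/\beta)$, the positivity of $a_\theta$ reads
\begin{equation}\label{support}
-\la Y,\omega(t_\theta)\ra>\sh d_\theta(p)\qquad\text{for }[p,Y]\in M.
\end{equation}
For $k\geq0$ we set
$$\Theta_k=\{\theta:\ |\theta-\theta_0|\leq\tfrac12,\ \beta>0,\ k\leq t_\theta<k+1\},\qquad F_k=\bigcup_{\theta\in\Theta_k}H_\theta.$$
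The next lemma is proved in Appendix \ref{app B}.

\begin{lem}\label{lem series}
The isometries \eqref{null rot} do not affect the thinness of $\theta_0$. If $M$ is normalized at $\theta_0$, then $\theta_0$ is thin if and only if both of the following hold:
\\ \emph{(T1)} $H_\theta=\emptyset$ whenever $\beta=0$;
\\ \emph{(T2)} $\sum_k\nu(F_k)<\infty$.
\end{lem}

\subsection{The three steps of the proof}
\begin{prop}\label{prop a}
Let $\gamma:[0,L)\to M$, $L<\infty$, be a smooth unit speed curve without limit in $M$. There is a point $\theta_0$ such that, once $M$ is normalized at $\theta_0$, condition \emph{(T1)} holds and there are points $x_j=\gamma(s_j)=[p_j,Y_j]$, $s_j\to L$, with $p_j$ convergent in $P$, $a(x_j)\to0$, $b(x_j)\to\infty$ and
\begin{equation}\label{integrable}
\int_0^\infty\inf_j\big(-\la Y_j,\omega(t)\ra\big)\,dt<\infty.
\end{equation}
\end{prop}

\begin{prop}\label{prop b}
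If $M$ is normalized and contains points $[p_j,Y_j]$ with $p_j$ bounded and satisfying \eqref{integrable}, then \emph{(T2)} holds.
\end{prop}

\begin{prop}\label{prop c}
Suppose that $M$ is normalized and satisfies \emph{(T1)} and \emph{(T2)}. There is a function $W>0$ on $\R\times P$, with $\log W$ Lipschitz and $\int_0^\infty W(s,o)\,ds<\infty$, having the following property. For every compact $B\subset P$ there is $s_0$ such that, for $s\geq s_0$ and $p\in B$, the geodesic $\tau\mapsto[p,\tn\tau\,\omega(s)]$ meets $M$ at a time $\tau(s,p)\leq2W(s,p)$.
\end{prop}

This intersection is unique and transverse, so it defines a local parametrization $x(s,p)$ of $M$. Note that $W(s,p)\to0$ as $s\to\infty$, locally uniformly in $p$.

\begin{proof}[Proof of Theorem \ref{thm1}]
If $M$ is incomplete, Propositions \ref{prop a} and \ref{prop b} and Lemma \ref{lem series} produce a thin point. If $\theta_0$ is thin, the curve $s\mapsto x(s,o)$, $s\geq s_0$, has finite length by \eqref{metric}. It has no limit in $M$, since $a\to0$ along it.
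\end{proof}

\subsection{The $C^0$ estimate}
Let $\tau_*=\tn^{-1}\sqrt{n(n-1)/(2c)}$. The Maclaurin inequality gives $\sigma_1\geq n/\tn\tau_*$.

\begin{lem}\label{lem C0}
Let $M$ be normalized, and let $q\in\X$ satisfy $a_\theta(q)>0$ for all $\theta$. Every future timelike geodesic from $q$ is strictly above $M$ after the proper time $\tau_*$.
\end{lem}
\begin{proof}
We may assume that $q$ is strictly below $M$. The part of the causal future $J^+(q)$ lying on or below $M$ is compact. Otherwise a generator of the light cone of $q$ would stay on or below $M$ up to infinity, in some direction $\theta$, and $a_\theta(q)\leq0$. So all the geodesics considered meet $M$, and $\rho$ has a negative minimum on $M\cap J^+(q)$, at an interior point $x$. There $q=\cs\tau\,x-\sn\tau\,N$ with $\tau>0$ and $\eps\tau<\pi$, and \eqref{rho} gives $\cs\tau\,g\geq\sn\tau\,h$. Taking the trace, we get $\tau\leq\tau_*$. Since $\rho$ is a decreasing function of the proper time from $q$, every geodesic meets $M$ by the time $\tau_*$.
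\end{proof}

\section{The $C^1$ estimate}\label{sec C1}
A convex hypersurface lies above its tangent hyperplanes. We show that $M$ lies above a fixed spacelike cone attached to each of them.

\begin{prop}\label{prop C1}
Let $C_n=2^{n+1}(n+1)$. For $x\neq q$ in $M$, the unit vector $v$ at $x$ tangent to the geodesic from $x$ to $q$ satisfies $\la v,N(x)\ra\leq C_n$. Equivalently,
$$\la q-x,N(x)\ra\leq C_n\sh\ell(x,q).$$
\end{prop}
\begin{proof}
Fix $q\in M$ and $R>0$, and let $\eta=R-\rho$. The set $\{\rho\leq R\}$ is compact, and $\rho\geq0$. Suppose that $\varphi=w\eta^n$ has a positive maximum on it. At that point $\nabla\rho\neq0$ and $dw/w=n\,d\rho/\eta$. By \eqref{rho}, $\nabla\rho$ is then a principal direction, with curvature
$$\lambda_1=-nw/\eta<0.$$
Let $F^{ij}=\sigma_1g^{ij}-h^{ij}$, and work in a principal basis. We have $F^{ii}>0$, $\sum_iF^{ii}\lambda_i=2c>0$ and $\sum_iF^{ii}=(n-1)\sigma_1\leq(n-1)F^{11}$. The Cauchy-Schwarz inequality gives
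$$(F^{11}\lambda_1)^2\leq\Big(\sum_{i\geq2}F^{ii}\lambda_i\Big)^2\leq(n-1)F^{11}\sum_{i\geq2}F^{ii}\lambda_i^2.$$
Hence $\sum_iF^{ii}\lambda_i^2\geq\frac{n}{n-1}F^{11}\lambda_1^2$, a form of an inequality of Ivochkina, Lin and Trudinger \cite{LT}. Since $\sigma_2$ is constant, \eqref{rho} and the Codazzi equation yield
$$F^{ij}\rho_{ij}=(n-1)\sigma_1(1+\eps\rho)-2cw,\qquad F^{ij}w_{ij}=w\sum_iF^{ii}\lambda_i^2-2c(1+\eps\rho).$$
Therefore
\begin{align*}
0&\geq F^{ij}(\log\varphi)_{ij}=\frac{F^{ij}w_{ij}}{w}-n\frac{F^{ij}\rho_{ij}}{\eta}-n(n+1)\frac{F^{11}|\nabla\rho|^2}{\eta^2}\\
&\geq\frac{F^{11}}{\eta^2}\Big(\frac{n}{n-1}w^2-n(n+1)\big(2\rho+\eps\rho^2+(1+\eps\rho)\eta\big)\Big)+\frac{2c}{w\eta}\big(nw^2-(1+\eps\rho)\eta\big).
\end{align*}
As $2\rho+\eps\rho^2+(1+\eps\rho)\eta\leq2R+\eps R^2$, this forces $w^2\leq n(n+1)(2R+\eps R^2)$. So $\varphi\leq(n+1)R^n\sqrt{2R+\eps R^2}$ on all of $\{\rho\leq R\}$. Given $x$, take $R=2\rho(x)$. We obtain $w(x)\leq C_n\sqrt{2\rho+\eps\rho^2}=C_n\sh\ell(x,q)$.
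\end{proof}

\section{Curves of finite length: proof of Proposition \ref{prop a}}\label{sec curves}
\subsection{An inscribed convex polygon}
The curve $\gamma$ leaves every compact set. Let $A=C_n+1$, $s_0=0$, $x_j=\gamma(s_j)$ and
$$s_{j+1}=\max\{s\in[s_j,L):\ \ell(x_j,\gamma(s))\leq A(s-s_j)\}.$$
The maximum exists because $\ell(x_j,\cdot)$ is proper. Short chords and arcs have length ratio close to $1$, so $s_{j+1}>s_j$, and the $s_j$ cannot accumulate before $L$. We have $\ell(x_j,x_{j+1})=A(s_{j+1}-s_j)$. Joining consecutive points by geodesics of $\X$, we obtain a spacelike polygon of length $L'=AL$.

\begin{lem}\label{lem polygon}
If $v^-$ and $v^+$ are the incoming and outgoing unit tangents at $x_j$, $j\geq1$, then $v^+-v^-$ is timelike and future-directed.
\end{lem}
\begin{proof}
By the maximality of $s_j$, $\ell(x_{j-1},x_{j+1})>\ell(x_{j-1},x_j)+\ell(x_j,x_{j+1})$. By the law of cosines this means that $\la v^-,v^+\ra>1$, so $v^+-v^-$ is timelike.

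Maximality also shows that the derivative of $\ell(x_{j-1},\gamma(s))$ at $s_j$, namely $\la v^-,\gamma'\ra$, is at least $A$. The projection of $v^-$ on $T_{x_j}M$ has squared norm $1+\la v^-,N\ra^2$, so $|\la v^-,N\ra|\geq\sqrt{A^2-1}>C_n$. Proposition \ref{prop C1} applies to $-v^-$ and to $v^+$. It follows that $\la v^-,N\ra>C_n\geq\la v^+,N\ra$, that is $\la v^+-v^-,N\ra<0$.
\end{proof}

\subsection{The asymptotic light ray}
Parametrize the polygon by arc length, as $x(s)$, $s\in[0,L')$. Let $\cC(s)\subset\R^{n+2}$ be the closed convex cone generated by $x$, by $\dot x$, and by the future causal vectors of $T_x\X$ orthogonal to $\dot x$. At a vertex there are two such cones, $\cC(s^\pm)$.

These cones decrease as $s$ increases. Along an edge this is clear, since $\ddot x=\eps x$ and the normal space is constant. At a vertex, Lemma \ref{lem polygon} provides $\phi>0$ and future unit timelike vectors $T^\pm\perp v^\pm$ with
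$$v^+=\cosh\phi\,v^-+\sinh\phi\,T^-,\qquad T^+=\sinh\phi\,v^-+\cosh\phi\,T^-.$$
This shows that $\cC(s^+)\subset\cC(s^-)$, and also that $v^+-v^-\in\cC(s^-)$.

Since $x$ is unbounded, so is $\dot x$. Let $\xi\neq0$ be a limit direction of an unbounded sequence of values of $\dot x$. It is a null vector belonging to every $\cC(s)$. Writing, for the moment, $a=-\la x,\xi\ra$ and $m=\la\dot x,\xi\ra=-\dot a$, we have
$$\xi=\eps a\,x+m\,\dot x+\xi^\perp,\qquad\eps a\geq0,\quad m\geq0,$$
with $\xi^\perp$ future causal or zero. Thus $m^2-\eps a^2=-\la\xi^\perp,\xi^\perp\ra\geq0$. This quantity is constant along the edges, where $\dot m=-\eps a$. At a vertex,
$$m^-=\cosh\phi\,m^+-\sinh\phi\,\la\xi,T^+\ra>m^+,$$
because equality would force $\xi=0$. So $m$ is non-increasing, $m>\eps a$ everywhere, and $\xi^\perp$ is timelike.

Let $T$ be a future unit timelike vector at $x(0)$ orthogonal to $\dot x(0)$, and let $\xi'$ be the positive multiple of $T-\dot x(0)$ with $\la\xi,\xi'\ra=-2$. We have $\la x(0),\xi'\ra=0$, after a translation if $\eps=0$. Then $-\la\cdot,\xi'\ra\geq0$ on $\cC(0)$, hence on every $\cC(s)$. Write
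$$x=\tfrac12(b_0\,\xi+a\,\xi')+Z_0,\qquad b_0=-\la x,\xi'\ra,\qquad Z_0\perp\xi,\xi'.$$
The function $b_0$ vanishes at $0$ and is non-decreasing and convex. Moreover $\xi'=\eps b_0x-\dot b_0\dot x+\xi'^\perp$, with $\xi'^\perp$ future causal or zero. Computing $\la\xi',\xi'\ra$ and $\la\xi,\xi'\ra$, we find
\begin{equation}\label{mb}
\dot b_0\geq\eps b_0,\qquad\eps ab_0+m\dot b_0\leq2.
\end{equation}

We claim that $\dot Z_0$ is bounded. If $\eps=0$, then $|\dot Z_0|^2=1-m\dot b_0\leq1$. If $\eps=1$, then $Z_0$ lies in a Lorentzian vector space, and \eqref{mb} and $m>a$ give
\begin{gather*}
\la Z_0,Z_0\ra=ab_0-1<0,\qquad\la Z_0\pm\dot Z_0,Z_0\pm\dot Z_0\ra=(a\mp m)(b_0\pm\dot b_0)\leq0,\\
\la Z_0+\dot Z_0,Z_0-\dot Z_0\ra=ab_0+m\dot b_0-2\leq0.
\end{gather*}
So both vectors $Z_0\pm\dot Z_0$ belong to the closed half-cone containing $Z_0$. In a Euclidean norm this gives $\|\dot Z_0\|\leq C\|Z_0\|$, and the claim follows from Gronwall's lemma.

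Thus $x-\frac12b_0\xi$ has bounded derivative and converges. Consequently $b_0\to\infty$, $\dot b_0\to\infty$, and $m\to0$ by \eqref{mb}. If $\eps=1$, then $a\to0$ and $\xi$ is a limit direction of $M$. If $\eps=0$, then $\xi$ is future-directed, and we add a constant to $a$ so that $a\to0$. Dividing the inequality $\la y-x_j,y-x_j\ra\geq0$ by $b_0(x_j)$ then shows that $a(y)\geq0$ for all $y\in M$. In both cases, after rescaling $\xi$ and $\xi'$, we have $a=a_{\theta_0}$ for some $\theta_0$. Finally, $a\leq(L'-s)m$ and $b_0\leq L'\dot b_0$, so $ab_0\to0$.

Now normalize $M$ at $\theta_0$, so that $\xi=e_n+e_{n+1}$. Along the polygon, $Z$ and $b-b_0$ have bounded derivatives. Hence
\begin{equation}\label{asympt}
Z\to p_\infty,\qquad b\to\infty,\qquad ab\to0,\qquad a/m\to0,\qquad|\dot b|\leq C/m.
\end{equation}
We check that $p_\infty\in P$. This is clear if $\eps=0$. If $\eps=1$, then $p_\infty\in\pm P$. The vector field $\Xi(X)=\la X,\xi\ra o-\la X,o\ra\xi$ on $\X$ is causal and nowhere zero, and it is future-directed at $o$, hence everywhere. So
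$$0>\la\Xi(x),\xi^\perp\ra=m\,\la o,mZ+a\dot Z\ra.$$
Dividing by $m^2$ gives $\la o,p_\infty\ra\leq0$, and so $p_\infty\in P$.

If $\beta(\theta)=0$, the inequality $a_\theta(x_j)>0$ gives $l_\theta(p_\infty)\leq0$. The linear form $l_\theta$ is then null or zero, and has constant sign on $P$. This proves (T1).

For $j$ large, $x_j=[p_j,Y_j]$ with $p_j\to p_\infty$ and $-\la Y_j,\omega(t)\ra\leq a(x_j)e^t+b(x_j)e^{-t}$. For $t$ large, let $x_{j(t)}$ be the first vertex after which $m\leq e^{-t}$. Before it we have $m\geq e^{-t-L'}$, because $\dot m\geq-m$ along the edges. By \eqref{asympt},
$$a(x_{j(t)})\leq\int_{\{m\leq e^{-t}\}}m\,ds,\qquad b(x_{j(t)})\leq C+C\int_{\{m\geq e^{-t-L'}\}}\frac{ds}{m}.$$
Multiply these inequalities by $e^t$ and $e^{-t}$ and integrate in $t$. By Fubini's theorem the results are at most $L'$ and $C+CL'e^{L'}$. This proves \eqref{integrable}, and Proposition \ref{prop a}.

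\section{The barriers}\label{sec barriers}
\subsection{A linear operator}
Let $M$ be normalized. To a function $V(t,p)$ on $\R\times P$ with $|V_t|<V$ we associate the points
$$x_V(t,p)=[p,\ V\omega(t)-V_t\,\omega'(t)].$$
They form the envelope of the hypersurfaces $\{-\la Y,\omega(t)\ra=V(t,p)\}$. If $V$ is small, this envelope has one large principal curvature and $n-1$ small ones, and \eqref{eq} becomes linear to first order. The operator which appears is
$$\cL=\Delta_P+c\,\partial_t^2-\mu,\qquad\mu=c+\eps(n-1).$$
The precise statement, proved in Appendix \ref{app A}, is as follows.

\begin{lem}\label{lem contact}
Given $V_*>0$, there are $\delta_0,C>0$ with the following property. Let $V$ be $C^2$ near $(t,p)$. Assume that at this point $|V_t|<V\leq V_*$, $\delta:=|DV|+|D^2V|\leq\delta_0$ and $x_V(t,p)\in M$.
\\ \emph{(a)} If $V\leq\delta_0$ at $(t,p)$, and $-\la Y,\omega(t')\ra\geq V(t',p')$ for all $t'$ near $t$ and all $[p',Y]\in M$ near $x_V(t,p)$, then $\cL V\leq C(V+\delta)^3$ at $(t,p)$.
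\\ \emph{(b)} If $V_{tt}<V$, and $x_V(t',p')$ is on or above $M$ for all $(t',p')$ near $(t,p)$, then $\cL V\geq-C\delta^2(V+\delta)$ at $(t,p)$.
\end{lem}

Let $\cG>0$ be the minimal Green function of $-\cL$. It is even in the difference of the $t$-variables, and its integral in $t$ is the Green function $G$ of $\mu-\Delta_P$, which has total mass $1/\mu$. The radial equation shows that, for $r\geq1$, $G(o,\cdot)$ is comparable to $r^{-(n-2)/2}e^{-\sqrt c\,r}$ if $\eps=0$. If $\eps=1$ it is comparable to $e^{-\kappa r}$, because $\kappa^2-(n-2)\kappa=\mu$. Thus
\begin{equation}\label{green}
G(o,q)\,dq\asymp d\nu(q)\qquad\text{on }\{r\geq1\},
\end{equation}
which explains the choice of $\nu$. The Harnack and Schauder estimates \cite{GT} hold with uniform constants on the homogeneous space $\R\times P$.

\subsection{The lower barrier: proof of Proposition \ref{prop b}}
Let $R=2+\sup_jr(p_j)$ and
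$$F'_k=\{p:\ r(p)>R,\ d_\theta(p)>2\text{ for some }\theta\in\Theta_k\},\qquad\mathcal E=\bigcup_{k\geq0}(k,k+1)\times F'_k.$$
Since $Y$ is future timelike, $\log(-\la Y,\omega(t)\ra)$ is $1$-Lipschitz in $t$. By \eqref{support}, if $[p,Y]\in M$ and $(t,p)$ is within distance $1$ of $\mathcal E$, then
\begin{equation}\label{near E}
-\la Y,\omega(t)\ra\geq e^{-2}.
\end{equation}
For a compact set $\mathcal E_0\subset\mathcal E$ let $V=\eta\int_{\mathcal E_0}\cG(\cdot,z)\,dz$. This function is continuous, at most $\eta/\mu$, and tends to $0$ at infinity. We claim that, for a small $\eta>0$ independent of $\mathcal E_0$,
\begin{equation}\label{lower}
-\la Y,\omega(t)\ra\geq(V+V^2)(t,p)\qquad\text{for all }t\in\R,\ [p,Y]\in M.
\end{equation}

Otherwise the supremum $\lambda$ of $V+V^2+\la Y,\omega(t)\ra$ is positive. Along a maximizing sequence $(t,p)$ is bounded, hence so is $Y$, and since $M$ is closed the supremum is attained. By \eqref{near E}, for $\eta$ small the corresponding point $(t,p)$ is at distance more than $1$ from $\mathcal E$. So $V$ is a positive solution of $\cL V=0$ in a unit ball around it, and $|DV|+|D^2V|\leq CV$ at that point. The function $\widetilde V=V+V^2-\lambda$ satisfies $x_{\widetilde V}(t,p)=[p,Y]$, and Lemma \ref{lem contact}(a) gives $\cL\widetilde V\leq CV^3$. On the other hand
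$$\cL\widetilde V=\mu V^2+2|\nabla V|^2+2cV_t^2+\mu\lambda>\mu V^2.$$
This is a contradiction if $\eta$ is small, and \eqref{lower} is proved.

For $z\in\mathcal E$, the Harnack inequality gives $\cG((t,o),z)\leq C\cG((t,p_j),z)$. Apply \eqref{lower} to the points $[p_j,Y_j]$, let $\mathcal E_0$ exhaust $\mathcal E$, and integrate over $t\geq0$. Since $\mathcal E\subset\{t>0\}$, we obtain from \eqref{green} and \eqref{integrable} that $\sum_k\nu(F'_k)<\infty$.

Finally let $p\in H_\theta$, $\theta\in\Theta_k$. The gradient line of $d_\theta$ from $p$ is a geodesic. Following it, we find a unit ball contained in $F'_k\cap B(p,2R+8)$. So the volume of this intersection is bounded below for $p\in F_k$. Integrating in $p$ with respect to $\nu$, whose density has Lipschitz logarithm, we get $\nu(F_k)\leq C\nu(F'_k)$. This proves (T2).

\subsection{The upper barrier: proof of Proposition \ref{prop c}}
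\subsubsection{Points to which the $C^0$ estimate applies}
By (T2) there is $k_0$ such that $o\notin F_k$ for $k\geq k_0$. For these $k$ let $g_k=\sup_{\theta\in\Theta_k}(\sh d_\theta)_+$, with $g_k=0$ if $\Theta_k$ is empty. A ray from $o$ meets $F_k$ in an interval $r>r_0$, on which $g_k\leq\sh(r-r_0)$. In polar coordinates the density of $\nu$ decays exponentially, with rate $\kappa-n+2>1$ if $\eps=1$. Integrating along the rays gives
\begin{equation}\label{gk}
\int_Pg_k\,d\nu\leq C\nu(F_k).
\end{equation}

For every $\theta\notin\bigcup_{k\geq k_0}\Theta_k$ we have
\begin{equation}\label{far}
l_\theta\leq C\beta e^r\qquad\text{on }P.
\end{equation}
Indeed, if $\beta=0$ this is (T1). If $\beta$ is bounded away from $0$, it holds because $f$ is bounded above. If $\beta$ is small and positive, then $|\theta-\theta_0|>\frac12$ and $\eps=1$. In this last case (T1) and the continuity of $f$ give $\sin f\leq-1/C$, so that
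$$l_\theta\leq(|\theta'|+\sin f)\cosh r=\frac{4\alpha\beta}{|\theta'|-\sin f}\cosh r\leq C\beta e^r.$$

Fix $\eta_0,V_*>0$ with $\tn^{-1}V_*>\tn^{-1}\eta_0+\tau_*$. At the point $q=[p,\eta_0\omega(t)]$, the function $a_\theta$ is a positive multiple of $\eta_0(\alpha e^{-t}+\beta e^t)-l_\theta(p)$. For $\theta\in\Theta_k$ this equals $2\sqrt{\alpha\beta}\,(\eta_0\cosh(t-t_\theta)-\sh d_\theta(p))$. If $\beta=0$ and $\theta\neq\theta_0$, then $l_\theta<0$. Together with \eqref{far}, this shows that
\begin{equation}\label{small}
a_\theta(q)>0\ \text{ for all }\theta\qquad\text{if }\ e^{r(p)-t}+\sup_{k\geq k_0}e^{-|t-k|}g_k(p)\ \text{ is small enough}.
\end{equation}

\subsubsection{Construction of the barrier}
For a large constant $D$ set
$$S(t,p)=\sum_{k\geq k_0}\frac{1}{\cosh\frac{t-k}{2}}\int_Pe^{-D\,d(p,q)}g_k(q)\,dq,\qquad V_0=\int_{\R\times P}\cG(\cdot,z)S(z)\,dz.$$
By \eqref{gk} and (T2), $S$ is integrable for $dt\,d\nu$. Either $S\equiv0$ or $\log S$ is Lipschitz. The ball $B(p,2)$ contains a unit ball on which $d_\theta\geq d_\theta(p)$, so $e^{-|t-k|}g_k\leq CS$.

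By \eqref{green}, $\int_\R V_0(t,o)\,dt<\infty$. So $V_0$ is a classical solution of $\cL V_0=-S$, and restricting its defining integral to a unit ball gives $S\leq CV_0$. The Harnack inequality for $\cL+S/V_0$ and the Schauder estimates then give $|DV_0|+|D^2V_0|\leq CV_0$. The first two derivatives of $V_0$ in $t$ are bounded by $V_0/2$, because the same is true of $S$.

Let $\Psi_\pm=\exp(\vartheta(\sqrt{1+r^2}\pm t))$, with $\vartheta\in(0,\frac12)$ so small that $\cL\Psi_\pm\leq0$. For $K,\eta>0$ and $\lambda\geq0$ define
$$U=K(V_0+\Psi_-)+\lambda\Psi_+,\qquad\phi=\log(1+U),\qquad W_\lambda=\eta\phi.$$
We have $\cL U\leq0$, $|DU|+|D^2U|\leq CU$ and $|U_t|,|U_{tt}|\leq U/2$, with $C$ independent of $K$ and $\lambda$. Since $U/(1+U)=1-e^{-\phi}\leq\min(1,\phi)$, the function $W=W_\lambda$ satisfies
\begin{gather*}
\delta:=|DW|+|D^2W|\leq C\eta\min(1,\phi),\qquad|W_t|\leq W/2,\qquad W_{tt}\leq W/2,\\
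\cL W\leq-\eta\mu(\phi-1+e^{-\phi})\leq-\tfrac13\eta\mu\,\phi\min(1,\phi).
\end{gather*}
In particular $\delta^2(W+\delta)\leq C\eta^3\phi\min(1,\phi)$. We fix $\eta$ so small that:
\\(i) where $W\leq V_*$, we have $\delta\leq\delta_0$ and the conclusion of Lemma \ref{lem contact}(b) fails;
\\(ii) where $W=V_*$, the point $x_W(t,p)$ is reached from $[p,\eta_0\omega(t)]$ by a future timelike geodesic of length greater than $\tau_*$.
\\Condition (ii) can be met by the choice of $V_*$, since $|W_t|\leq\eta$. We then fix $K$ so large that \eqref{small} applies wherever $W\leq V_*$. This is possible because $V_0+\Psi_-\leq e^{V_*/\eta}/K$ there. By Lemma \ref{lem C0}, $x_W$ is strictly above $M$ where $W=V_*$.

\subsubsection{Comparison}
For $\lambda>0$ the sets $\Omega_\lambda=\{W_\lambda\leq V_*\}$ are compact, decrease with $\lambda$, and are empty for $\lambda$ large. We claim that $x_{W_\lambda}(\Omega_\lambda)$ is strictly above $M$ for every $\lambda>0$. If not, there is a largest $\lambda$ for which some point $x_{W_\lambda}(t,p)$, $(t,p)\in\Omega_\lambda$, is on or below $M$. There $W_\lambda<V_*$. Near $(t,p)$ the points $x_{W_\lambda}$ are thus limits of points $x_{W_{\lambda'}}$, $\lambda'>\lambda$, which are above $M$. So Lemma \ref{lem contact}(b) applies, in contradiction with (i).

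Let $\lambda\to0$ and take $W=W_0$. Then $\log W$ is Lipschitz, $\int_0^\infty W(t,o)\,dt<\infty$, and $x_W(t,p)$ is on or above $M$ whenever $W(t,p)<V_*$. The last condition holds for $p\in B$ and $t$ large. Now
$$W\omega(t)-W_t\,\omega'(t)=\sqrt{W^2-W_t^2}\ \omega(s),\qquad s=t-\tanh^{-1}(W_t/W),$$
so $|s-t|<1$ and every large $s$ is obtained in this way. The geodesic $\tau\mapsto[p,\tn\tau\,\omega(s)]$ starts below $M$. It therefore meets $M$ with $\tau\leq\tn\tau\leq W(t,p)\leq2W(s,p)$. This proves Proposition \ref{prop c}.

\section{The metric completion: proof of Theorem \ref{thm2}}\label{sec completion}
Let $\theta_0$ be thin and $M$ normalized at $\theta_0$. Let $B\subset P$ be a closed ball. Choose $s_0$ so that Proposition \ref{prop c} holds on the $1$-neighbourhood of $B$, with $\tau\leq1$. The set $M_B=x([s_0,\infty)\times B)$ is closed in $M$, since $a\to0$ as $s\to\infty$.

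\begin{lem}\label{lem lip}
The projection $p:M_B\to P$ has bounded differential.
\end{lem}
\begin{proof}
It suffices to bound $Z(N)$, since the gradients on $M_B$ of the components of $Z$ are then bounded. Fix $x=x(s,p)\in M_B$ and put
$$\widehat N=N+C_nx,\qquad\psi(s')=-\la\omega(s'),\widehat N\ra,\qquad\Lambda=1+\|Z(\widehat N)\|+\sn\tau\,\psi(s).$$
Here $\psi(s)>0$, because $N$ is future-directed. We have $\psi''=\psi$. Since $\la\widehat N,\widehat N\ra=2C_n\la x,\widehat N\ra+O(1)=O(\Lambda)$, we also have
\begin{equation}\label{psi}
\psi^2-\psi'^2=\la Z(\widehat N),Z(\widehat N)\ra-\la\widehat N,\widehat N\ra\leq C\Lambda^2.
\end{equation}

Let $p'\in P$ be at distance $1$ from $p$, in the direction of the component of $\widehat N$ tangent to $P$ at $p$. Let $y=x(s',p')$ with $s'\geq s_0$, and $\tau'=\tau(s',p')$. Proposition \ref{prop C1} and the inequality $\sh\ell\leq1+\frac12\la x-y,x-y\ra$ give $\la y-x,\widehat N\ra\leq C$. Hence
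$$\sn\tau'\,\psi(s')\geq\cs\tau'\,\la p',\widehat N\ra-\la x,\widehat N\ra-C\geq\Lambda/C-C.$$
For $\eps=0$ the last step holds because the middle term is $\la p'-p,\widehat N\ra+\tau\psi(s)-C$. For $\eps=1$ it holds because $\la x,\widehat N\ra=-C_n$ and $\cos\tau\,\la p,\widehat N\ra=\sin\tau\,\psi(s)-C_n$.

Suppose that $\Lambda$ is large. Then $\psi(s')\geq\Lambda/(C\tau')$, and $\tau'\to0$ uniformly as $s'\to\infty$. By \eqref{psi} there is $s_1$, independent of $x$, such that $\psi'\neq0$ on $[s_1,\infty)$. Since $\psi\to\infty$, we have $\psi'>0$ there. If $s\geq s_1$, it follows that $\psi(s)\geq\psi(s_1)\cosh(s-s_1)\geq\Lambda e^s/C$, and so $b(x)=e^s\sn\tau\leq C$. This bound is obvious if $s\leq s_1$. Thus $\Lambda$ can only be large on a compact subset of $M_B$, and it is bounded.
\end{proof}

By \eqref{metric}, $g\leq g_P+\tau^2ds^2$ on $M_B$. So $x(s,p)$ converges in $\overline M$ as $s\to\infty$, locally uniformly in $p$, and the limit defines a $1$-Lipschitz map $\iota:P\to\overline M\setminus M$.

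Let $p$ be interior to $B$. A curve starting at $x(s,p)$, $s\geq s_0+1$, can only leave $M_B$ by reaching the part above $\partial B$, or by crossing the compact piece $s_0\leq s\leq s_0+1$. By Lemma \ref{lem lip}, its length is then at least some $\delta>0$ independent of $s$. Consequently $M_B\cup\iota(B)$ is a neighbourhood of $\iota(p)$, and $d(p,p')\leq C\,d(\iota(p),\iota(p'))$ whenever the latter distance is less than $\delta$. So $\iota$ is injective and locally bi-Lipschitz, and $x$ extends to a homeomorphism from $[s_0,\infty]\times B$ onto that neighbourhood. This gives boundary charts, and shows that $\iota(P)$ is open in $\overline M\setminus M$. Points of $M$ tending to $\iota(p)$ go to infinity in the direction $\theta_0$, so distinct thin points give disjoint sets $\iota(P)$.

It remains to see that these sets cover $\overline M\setminus M$. Any point of $\overline M\setminus M$ is the end of a smooth curve of finite length in $M$. By Propositions \ref{prop a} and \ref{prop b}, the associated point $\theta_0$ is thin. For $j$ large $x_j=x(s'_j,p_j)$, where $s'_j=\frac12\log(b(x_j)/a(x_j))\to\infty$ and $p_j\to p_\infty$. The given point is therefore $\iota(p_\infty)$, and Theorem \ref{thm2} is proved.

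\appendix
\section{The second fundamental form of an envelope}\label{app A}
We prove Lemma \ref{lem contact}. Extend $V(t,\cdot)$ to the cone over $P$ by homogeneity of degree one, and let $\Phi(X,t)=-\la X,\omega(t)\ra-V(t,Z)$. At the point $(t,p)$ put
$$\varrho=V-V_{tt},\qquad Q=\nabla^2V-\eps Vg_P,\qquad\chi=\big(1+\eps(V^2-V_t^2)\big)^{-\frac12},\qquad m=V+\delta,$$
where $\nabla$ refers to $P$. Then $\cL V=\tr Q-c\varrho$, and $\varrho$ and $Q$ are $O(m)$.

At $x=x_V(t,p)$ we have $\Phi=\Phi_t=0$ and $\Phi_{tt}=\chi\varrho$. The gradients on $\X$ of $\Phi$ and $\Phi_t$ are $-wN_0$ and $-\zeta$, where
$$wN_0=\omega+\nabla V-\eps Vp,\qquad w=(1+\eps V^2-|\nabla V|^2)^{\frac12},\qquad\zeta=\omega'+\nabla V_t-\eps V_tp.$$
The vector $N_0$ is unit, timelike and future-directed, and
$$w\chi=1+O(\delta^2),\qquad\la\zeta,\zeta\ra=1+O(\delta^2),\qquad\la\zeta,N_0\ra=O(\delta).$$
Since $\Phi$ is homogeneous and vanishes at $x$, its Hessian on $\X$ at $x$ is its flat Hessian, which is $-\chi\,Q(dp,dp)$. On $N_0^\perp\subset T_x\X$ define
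$$h_0=\frac1w\Big(\frac{\la\zeta,\cdot\ra^2}{\chi\varrho}+\chi\,Q(dp,dp)\Big).$$

In case (a), $\Phi$ has a local minimum on $M\times\R$ at $(x,t)$, so $N=N_0$. Its Hessian there has diagonal blocks $wh-\chi Q(dp,dp)$ and $\chi\varrho$, and non-zero mixed term $-\la\zeta,\cdot\ra$. Hence $\varrho>0$ and $h\geq h_0$. In case (b), the local minimum of $\Phi(X,\cdot)$ is a $C^2$ function of $X$. Its zero set consists of points $x_V(t',p')$ and has second fundamental form $h_0$ at $x$. It touches $M$ from above, so $h\leq h_0$.

The space $\Pi=N_0^\perp\cap\zeta^\perp$ is spanned by the derivatives of $x_V(t,\cdot)$, along which $dY=O(\delta)\,dp$ in the basis $\omega,\omega'$. The metric of $\X$ is $\chi^2(g_P+\la dY,dY\ra)+\eps\chi^4\la Y,dY\ra^2$, so it equals $\chi^2g_P+O(\delta^2)$ on $\Pi$. The unit vector $e\in N_0^\perp$ orthogonal to $\Pi$ is proportional to $\zeta+\la\zeta,N_0\ra N_0$, and $dp(e)=O(\delta)$. Therefore
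$$\tr_\Pi h_0=\tr Q+O(\delta^2m),\qquad\varrho\,h_0(e,e)=1+O(\delta^2),$$
and all the entries of $h_0$ other than $h_0(e,e)$ are $O(m)$.

In case (a), $m$ is small, so $\sigma_1(h_0)>0$. The monotonicity of $\sigma_2$ on the cone $\{\sigma_1,\sigma_2>0\}$ gives $\sigma_2(h_0)\leq c$. Since $\varrho\,\sigma_2(h_0)=\tr Q+O(m^3)$, we obtain $\cL V\leq Cm^3$.

In case (b), $\tr_\Pi h=\sigma_1-h(e,e)$ is positive, so $0<\tr_\Pi h\leq\tr_\Pi h_0\leq C\delta$. Hence
$$c=\sigma_2(h)\leq h(e,e)\tr_\Pi h+\tfrac12(\tr_\Pi h)^2\leq h_0(e,e)\tr_\Pi h_0+C\delta^2.$$
Multiplying by $\varrho$ gives $c\varrho\leq\tr Q+C\delta^2m$, as required.

\section{Elementary properties of the series}\label{app B}
\begin{proof}[Proof of Lemma \ref{lem series}]
Near $\theta_0$ we have $\beta=O(|\theta-\theta_0|^2)$. An isometry \eqref{null rot} changes the coefficient $\alpha$ of $a_\theta$ by $O(|\theta-\theta_0|)$, leaves $\beta$ unchanged, and adds $\beta(2\la Z,z\ra+z_0)$ to $l_\theta$. So the image $\tilde\theta$ of $\theta$ satisfies $|\tilde\theta-\theta_0|\sim|\theta-\theta_0|$, and the inequality $v\cdot\theta'<\sn f$ defining $H_\theta$ is modified by $O(|\theta'|^2(1+|v|))$.

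The points added in this way to $E_k$ within $\{|v|\leq k\}$ lie at distance $O(k2^{-k})$ from the boundary of a convex set. They have Lebesgue measure $O(k^{n-1}2^{-k})$. The density $d\nu/dv$ is square integrable, and $\sum_k\nu(\{|v|>k\})<\infty$. So the convergence of \eqref{series} is preserved, and the same argument applies to the inverse isometry.

Now let $M$ be normalized. If (T1) fails at $\theta$, then $\eps=1$ and $f(\theta)=d_S(\theta,\theta_0)>0$. This equality then holds along the arc from $\theta_0$ to $\theta$. So $E_k=P$ for $k$ large, and $\theta_0$ is not thin.

Assume (T1), so that only the points with $\beta>0$ contribute to either series. For $|\theta-\theta_0|\leq\frac12$ let $w_\theta=-d_\theta(o)$. We have $|\theta'|=2\sqrt{\alpha\beta}\cosh(\eps w_\theta)$ and $\frac78\leq\alpha\leq1$, so
\begin{equation}\label{scales}
t_\theta=-\log|\theta-\theta_0|+\eps|w_\theta|+O(1).
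\end{equation}
If $\eps=0$, this proves that \eqref{series} and (T2) are equivalent.

Let $\eps=1$, and suppose that one of the two series converges. Then $w_\theta\geq1$ near $\theta_0$. By (T1), $w_\theta\to+\infty$ when $\theta$ tends to any other zero of $\beta$. So the points with $w_\theta<1$ affect only finitely many terms of each series, and we discard them.

Call the point of $\overline{H_\theta}$ closest to $o$ its \emph{foot}, and cover $P$ by unit balls $B_i$ with bounded overlap. For any family of our half-spaces,
$$\nu\Big(\bigcup H_\theta\Big)\asymp\sum_{B_i\text{ contains a foot}}\nu(B_i).$$
The lower bound holds because each half-space contains half of the unit ball around its foot. For the upper bound, let $w$ be the distance from $o$ to the center of $B_i$. The half-spaces with foot in $B_i$ lie in the part $r\geq w-1$ of a cone of angle $Ce^{-w}$ at $o$, whose measure is at most $Ce^{-\kappa w}\leq C\nu(B_i)$.

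Each series is thus comparable to $\sum_iN_i\,\nu(B_i)$, where $N_i$ is the number of indices $k$ for which $A_k$, respectively $\Theta_k$, contains a point with foot in $B_i$. For such points $w_\theta$ is constant up to a bounded error. By \eqref{scales}, the two numbers $N_i$ are comparable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Here $K=-1-c$, $\kappa=\sqrt{|K|}$ and $d\nu=(1-v^2)^{\kappa/2-1}dv$. Take $\theta_0=0$ and $f(0)=0$. For a small angle $\theta$, the set $H_\theta$ is an interval ending at $1$ or $-1$, of length
$$1+\frac{\sin f(\theta)}{\sin|\theta|}\asymp\frac{|\theta|+f(\theta)}{|\theta|}.$$
Its measure is comparable to the power $\kappa/2$ of its length. On each side of $0$, $|\theta|+f(\theta)$ is a non-decreasing function of $|\theta|$. So \eqref{series} holds if and only if the integral in the statement converges. By Theorem \ref{thm1} and the comparison principle, only surjectivity remains to be proved.

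By \cite{BoSe}, $f$ is the boundary value of an entire achronal graph with convex future which is a smooth spacelike surface of curvature $K$, except on lightlike triangles, each spanned by two consecutive lightlike segments of the graph of $f$. Suppose that there is such a triangle, and let $\theta_0$ be the common end of the two segments. The plane of the triangle supports the surface from below, and it is the past or the future light cone of $(\theta_0,f(\theta_0))$. In the first case $f=f(\theta_0)-|\theta-\theta_0|$ near $\theta_0$. In the second case the surface, being achronal, coincides with the plane, and $f$ has that form near $\theta_0+\pi$. Either way the integral converges at some point. So if it diverges everywhere, the surface is spacelike, and it is complete by Theorem \ref{thm1}.
\end{proof}

\begin{thebibliography}{BDMS}
\bibitem[Bay1]{Bay} P. Bayard, \emph{The Dirichlet problem for the prescribed scalar curvature in Anti-de Sitter space}, arXiv:2606.07360.
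\bibitem[Bay2]{Bay2} P. Bayard, \emph{Entire spacelike hypersurfaces of prescribed scalar curvature in Minkowski space}, Calc. Var. Partial Differential Equations 26 (2006).
\bibitem[BS]{BS} P. Bayard and A. Seppi, \emph{Entire hypersurfaces of constant scalar curvature in Minkowski space}, arXiv:2408.10042.
\bibitem[BDMS]{BDMS} F. Bonsante, J. Danciger, S. Maloni and J.-M. Schlenker, \emph{The induced metric on the boundary of the convex hull of a quasicircle in hyperbolic and anti de Sitter geometry}, Geom. Topol. 25 (2021), arXiv:1902.04027.
\bibitem[BoSe]{BoSe} F. Bonsante and A. Seppi, \emph{Area-preserving diffeomorphisms of the hyperbolic plane and $K$-surfaces in Anti-de Sitter space}, J. Topol. 11 (2018), arXiv:1610.05701.
\bibitem[BSS1]{BSS2} F. Bonsante, A. Seppi and P. Smillie, \emph{Complete CMC hypersurfaces in Minkowski $(n+1)$-space}, Comm. Anal. Geom. 31 (2023).
\bibitem[BSS2]{BSS3} F. Bonsante, A. Seppi and P. Smillie, \emph{Completeness of convex entire surfaces in Minkowski 3-space}, arXiv:2207.10019.
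\bibitem[CY]{CY} S.-Y. Cheng and S.-T. Yau, \emph{Maximal space-like hypersurfaces in the Lorentz-Minkowski spaces}, Ann. of Math. 104 (1976).
\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.
\bibitem[Ko]{Ko} N. Korevaar, \emph{A priori interior gradient bounds for solutions to elliptic Weingarten equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987).
\bibitem[LT]{LT} M. Lin and N. S. Trudinger, \emph{On some inequalities for elementary symmetric functions}, Bull. Austral. Math. Soc. 50 (1994).
\bibitem[Tre]{Tre} E. Trebeschi, \emph{Constant mean curvature hypersurfaces in Anti-de Sitter space}, arXiv:2308.12167.
\end{thebibliography}

\end{document}
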